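\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheoremstyle{thm}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmnumber{#2.~}\thmname{#1}}
\newtheoremstyle{txt}{}{}{\normalfont}{}{\bfseries}{.}{ }{\thmnumber{#2.~}\thmnote{#3}}
\theoremstyle{thm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{txt}
\newtheorem{parag}[theorem]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\textit{#1}\ }

\title[Non-differentiability at every point]{The decomposability bundle and the non-differentiability of Lipschitz maps at every point}
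\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alberti and Marchese attached to every finite measure $\mu$ on $\R^n$ a bundle of subspaces along which all Lipschitz functions are differentiable $\mu$-a.e., and showed that off this bundle differentiability can fail $\mu$-a.e. We prove that these bundles are the only obstruction to the failure of differentiability at \emph{every} prescribed point. Given an analytic set of pairs $(x,W)$, with $W$ a linear subspace, there is a Lipschitz map $f:\R^n\to\R^n$ which is non-differentiable at $x$ along $W$ for all these pairs if and only if no decomposability bundle contains one of the prescribed subspaces on a set of positive measure. If the bundles have dimension at most $k$ at the points concerned, the codomain can be taken to be $\R^{k+1}$, and this is optimal.
\end{abstract}

\maketitle

\section{Introduction}

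By Rademacher's theorem, a Lipschitz map on $\R^n$ is differentiable outside a Lebesgue null set. A converse can be sought in two ways. One can fix a measure and ask for non-differentiability almost everywhere, or fix a set and ask for it at every point.

The first problem was solved by G.~Alberti and A.~Marchese \cite{AM}. To each finite measure $\mu$ they associate the \emph{decomposability bundle} $V(\mu,\cdot)$, a map into the set $\Gr(\R^n)$ of all linear subspaces of $\R^n$ (see \S\ref{p-bundle}). Their Theorem~1.1 has two parts. Every Lipschitz function is differentiable with respect to $V(\mu,x)$ at $\mu$-a.e.~$x$; and some Lipschitz function has, at $\mu$-a.e.~$x$, no derivative in any direction outside $V(\mu,x)$.

The second problem is more delicate. On the line, every null set consists of non-differentiability points of some Lipschitz function \cite{Za}. In higher dimension the codomain matters: for $m<n$ there is a null set in $\R^n$ that contains a differentiability point of every Lipschitz map into $\R^m$ (D.~Preiss \cite{Pr} for $m=1$, D.~Preiss and G.~Speight \cite{PS} in general). For $m\ge n$ a converse has been announced in \cite{ACP1,ACP2,CJ}; see \S\ref{p-lit}.

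\medskip
In this paper we treat the second problem in the same generality as the first, directions included. We prescribe a set $\A\subset\R^n\times\Gr(\R^n)$, write $\A_x:=\{W:(x,W)\in\A\}$, and look for one map whose differentiability at $x$ fails along every $W\in\A_x$, with no exceptional points. The first part of the theorem of Alberti and Marchese gives a necessary condition for each measure. Our main result says that these conditions, taken together, are sufficient.

To control the codomain we denote by $\delta(E)$, for $E\subset\R^n$, the least integer $k\ge-1$ such that
\[
\dim V(\mu,x)\le k\quad\text{for $\mu$-a.e.~$x\in E$ and every finite measure $\mu$.}
\]

\begin{theorem}\label{t-main}
Let $\A$ be an analytic (for instance, Borel) subset of $\R^n\times\Gr(\R^n)$. The following are equivalent:
\begin{itemize}
\item[(i)] for every finite measure $\mu$ and $\mu$-a.e.~$x$, no $W\in\A_x$ is contained in $V(\mu,x)$;
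\item[(ii)] there is a Lipschitz map $f:\R^n\to\R^n$ such that, for every $(x,W)\in\A$, $f$ is not differentiable at $x$ with respect to $W$;
\item[(iii)] there is such a map with values in $\R^m$ for some $m$.
\end{itemize}
If these hold and $E:=\{x:\A_x\ne\varnothing\}$ satisfies $\delta(E)\le k$, with $0\le k\le n-1$, then $f$ can be taken with values in $\R^{k+1}$. For no such $k$ can the number $k+1$ be lowered in general.
\end{theorem}

By a \emph{curve} we mean a $C^1$ path parametrized by arc length. A \emph{tangent field} is a Borel map $\sigma:\R^n\to\Gr(\R^n)$ such that $\dot\gamma(t)\in\sigma(\gamma(t))$ for a.e.~$t$ and every curve $\gamma$. The first corollary is the everywhere version of \cite[Theorem~1.1(ii)]{AM}.

\begin{corollary}\label{c-field}
For a Borel map $\sigma:\R^n\to\Gr(\R^n)$ the following are equivalent:
\begin{itemize}
\item[(i)] $V(\mu,x)\subset\sigma(x)$ for $\mu$-a.e.~$x$ and every finite measure $\mu$;
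\item[(ii)] $\sigma$ is a tangent field;
\item[(iii)] there is a Lipschitz map $f:\R^n\to\R^n$ such that the derivative $D_vf(x)$ does not exist for any $x\in\R^n$ and any $v\notin\sigma(x)$.
\end{itemize}
If $\dim\sigma(x)\le k$ wherever $\sigma(x)\ne\R^n$, the codomain in (iii) can be taken to be $\R^{k+1}$.
\end{corollary}

The second says that Lebesgue's differentiation theorem along curves is the only constraint on directional derivatives.

\begin{corollary}\label{c-curves}
Let $n\ge2$ and let $A\subset\R^n\times S^{n-1}$ be analytic. There is a Lipschitz map $f:\R^n\to\R^n$ such that $D_vf(x)$ does not exist for any $(x,v)\in A$ if and only if $(\gamma(t),\dot\gamma(t))\notin A$ for a.e.~$t$ and every curve $\gamma$.
\end{corollary}

\begin{corollary}\label{c-dim}
For an analytic set $E\subset\R^n$ and $0\le k\le n-1$ the following are equivalent:
\begin{itemize}
\item[(i)] $\delta(E)\le k$;
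\item[(ii)] there is a tangent field of dimension at most $k$ at every point of $E$;
\item[(iii)] there is a Lipschitz map $f:\R^n\to\R^{k+1}$ which at no point of $E$ is differentiable with respect to a subspace of dimension $k+1$.
\end{itemize}
In particular, for every Lebesgue null set there is a Lipschitz map $\R^n\to\R^n$ which is differentiable at none of its points.
\end{corollary}

The $k+1$ components of the map in Theorem~\ref{t-main} come from $k+1$ applications of the following result on real-valued functions. Here $D^\pm_v$ denote the upper and lower one-sided derivatives.

\begin{theorem}\label{t-scalar}
Let $E\subset\R^n$ be analytic with $\delta(E)\le k$, where $0\le k\le n-1$. Then there are a tangent field $\sigma$ and a Lipschitz function $f:\R^n\to\R$ such that, for every $x\in E$:
\begin{itemize}
\item[(i)] $\dim\sigma(x)\le k$;
\item[(ii)] if $\dim\sigma(x)=k$, there is $a(x)>0$ with
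\[
D^+_vf(x)-D^-_vf(x)\ge a(x)\,\dist(v,\sigma(x))\quad\text{for all $v\in\R^n$.}
\]
\end{itemize}
\end{theorem}

Thus a single real-valued function has the property in \cite[Theorem~1.1(ii)]{AM} simultaneously for all measures on $E$ whose bundle has dimension $k$.

\begin{parag}[Earlier and related work]\label{p-lit}
G.~Alberti, M.~Cs\"ornyei and D.~Preiss \cite{ACP1,ACP2} introduced tangent fields of sets. Their definition is a priori stronger than ours, since it asks for open covers of small \emph{width}. They announced that the sets with an $(n-1)$-dimensional tangent field are the subsets of non-differentiability sets of Lipschitz maps $\R^n\to\R^n$, together with analogues for $k$-dimensional fields. M.~Cs\"ornyei and P.W.~Jones \cite{CJ} announced that all null sets are of this type. A.~M\'ath\'e announced that, up to a change of cone, width can be computed with Borel sets instead of open ones (see \cite[Section~1]{MP}). As far as we know, the proofs of these announcements have not been published. O.~Maleva and D.~Preiss \cite{MP} construct real-valued functions on sets that have zero width locally; with M\'ath\'e's result this covers the case $k=0$ above.

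We therefore claim no priority for the cases $k=0$ and $k=n-1$ of Corollary~\ref{c-dim}, nor for the link between its statements (ii) and (iii). What we believe to be new is the criterion in terms of measures, for arbitrary $\A$ and every $k$, with the optimal codomain. Our proofs use none of the announced results. The theorem of G.~De~Philippis and F.~Rindler \cite{DR} is used only for the statement on null sets and for the optimality of $k+1$.

Several ingredients have precedents. In the plane, a function of the kind in Theorem~\ref{t-scalar} was built in \cite{CPT} on a particular $G_\delta$ set containing a dense set of lines, and the use of decaying multipliers in Section~\ref{s-scalar} is in the spirit of that paper. Gluing by partitions of unity and averaging over nested neighbourhoods appear in \cite[Section~2]{MP}. The duality in Lemma~\ref{l-compact} is of the kind used for a single measure in \cite{BCJ,AAB}. A.~G\'asp\'ar \cite{Ga} recently covered Lebesgue null sets by generalized strips of small total width, a statement related to the case $k=n-1$ of Proposition~\ref{p-zero}.
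\end{parag}

\begin{parag}[What is not proved]
For a single measure, \cite{AM} gives a real-valued function even when the dimension of the bundle varies. We do not reprove this, and by \cite{Pr} it has no counterpart in Theorem~\ref{t-main}. We describe the \emph{subsets} of non-differentiability sets, and do not decide which sets are exactly non-differentiability sets, as \cite{Za} does on the line. Nor do we characterize the individual sets $E$ for which a codomain of dimension less than $\delta(E)+1$ suffices.
\end{parag}

Section~\ref{s-not} collects the notation and the facts taken from \cite{AM}. In Section~\ref{s-cap} we pass from measures to sets by means of a Choquet capacity. Section~\ref{s-scalar} contains the proof of Theorem~\ref{t-scalar}, and Section~\ref{s-main} that of Theorem~\ref{t-main} and its corollaries. Three routine proofs are deferred to the appendix (Section~\ref{s-app}).

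\section{Bundles and tangent fields}\label{s-not}

\begin{parag}[Notation]
Measures are Borel, finite and, unless otherwise stated, positive. When no measure is named, ``a.e.'' refers to Lebesgue measure. A map $f$ is differentiable at $x$ with respect to a subspace $W$ if the restriction of $f$ to $x+W$ is differentiable at $x$. We write $df$ for the derivative, $B(x,r)$ for the open ball, $\|L\|$ and $L^*$ for the operator norm and the adjoint of a linear map, and $z\otimes w$ for the map $v\mapsto (w\cdot v)z$. On $n\times n$ matrices, $A\cdot B$, $|A|$ and $\dist$ refer to the Euclidean structure.
\end{parag}

\begin{parag}[The decomposability bundle]\label{p-bundle}
Consider all measurable families $\mu_t=1_{E_t}\Haus^1$, $t\in[0,1]$, where each $E_t$ is $1$-rectifiable and $\int\mu_t\,dt$ is finite and absolutely continuous with respect to $\mu$. Then $V(\mu,\cdot)$ is the smallest Borel map $V:\R^n\to\Gr(\R^n)$, up to $\mu$-null sets, such that for each of these families $V(x)$ contains the tangent line of $E_t$ at $x$ for $\mu_t$-a.e.~$x$ and a.e.~$t$ \cite[\S2.7]{AM}.

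A \emph{normal $1$-current} is a finite $\R^n$-valued measure whose distributional divergence is a finite measure. We use the following results of \cite{AM}; the last two are needed only for Corollary~\ref{c-curves}.
\begin{itemize}
\item[(A)] Every Lipschitz map $\R^n\to\R^m$ is differentiable with respect to $V(\mu,x)$ at $\mu$-a.e.~$x$ (Theorem~1.1(i)).
\item[(B)] The Radon--Nikod\'ym density of a normal $1$-current with respect to $\mu$ belongs to $V(\mu,x)$ at $\mu$-a.e.~$x$ (Proposition~5.6).
\item[(C)] If $n\ge2$, every vectorfield in $L^1(\mu)$ that belongs to $V(\mu,x)$ at $\mu$-a.e.~$x$ is such a density (Corollary~6.4).
\item[(D)] If $T=\tau|T|$ is a normal $1$-current, then $|T|=\int 1_{E_t}\Haus^1\,dt$, where the sets $E_t$ are $1$-rectifiable and, for a.e.~$t$, $\tau$ is tangent to $E_t$ at $\Haus^1$-a.e.\ point of $E_t$ (Theorem~5.5).
\end{itemize}
\end{parag}

\begin{lemma}\label{l-field}
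\textup{(i)} If $\sigma$ is a tangent field, then $V(\mu,x)\subset\sigma(x)$ for $\mu$-a.e.~$x$ and every $\mu$.

\textup{(ii)} If $F$ is a Lipschitz map from $\R^n$ to a separable Hilbert space and $\gamma$ is a curve, then $D_{\dot\gamma(t)}F(\gamma(t))$ exists for a.e.~$t$.
\end{lemma}

\begin{proof}
A $1$-rectifiable set is covered, up to an $\Haus^1$-null set, by countably many curves, and it has the same tangent line as each of them at almost every common point. Hence $\sigma$ is among the maps of which $V(\mu,\cdot)$ is the smallest, and (i) follows. For (ii), the Lipschitz path $F\circ\gamma$ is differentiable at a.e.~$t$, and $F(\gamma(t+h))=F(\gamma(t)+h\dot\gamma(t))+o(h)$.
\end{proof}

\section{A capacity}\label{s-cap}

In this section $k$ is fixed, with $0\le k\le n-1$. We show that if $\delta(E)\le k$ there are uniformly small maps whose derivative, near $E$, resembles a projection of rank at least $n-k$.

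\begin{parag}[Admissible maps]
Consider the compact convex sets of symmetric $n\times n$ matrices
\[
\PP:=\{A:\ 0\le A\le I\},\qquad \PP_k:=\{A\in\PP:\ \tr A\ge n-k\}.
\]
The set $\PP$ is the convex hull of the orthogonal projections, and its diameter is $\sqrt n$. A Lipschitz map $g:\R^n\to\R^n$ is \emph{$s$-admissible} for a set $E$ if
\begin{itemize}
\item[(a)] $|g|\le s$ everywhere and $\dist(dg,\PP)\le s$ a.e.;
\item[(b)] $\dist(dg,\PP_k)\le s$ a.e.\ in some open set containing $E$.
\end{itemize}
We denote by $c(E)$ the infimum of all $s$ for which such a map exists. Taking $g=0$ gives $c(E)\le\sqrt n$.
\end{parag}

\begin{proposition}\label{p-zero}
If $E$ is analytic and $\delta(E)\le k$, then $c(E)=0$.
\end{proposition}

We shall use this result in the following local form, which is deduced from it in Section~\ref{s-app}.

\begin{proposition}\label{p-local}
Let $E$ be analytic with $\delta(E)\le k$, let $U\supset E$ be open, let $\omega:U\to(0,\infty)$ be continuous, and let $\eps>0$. Then there are a Lipschitz map $g:\R^n\to\R^n$ and an open set $U'$ with $E\subset U'\subset U$ such that
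\begin{itemize}
\item[(i)] $|g|\le\omega$ in $U$ and $\dist(dg,\PP)\le\eps$ a.e.;
\item[(ii)] $g$ is smooth in $U'$ and $\dist(dg,\PP_k)\le\eps$ everywhere in $U'$.
\end{itemize}
\end{proposition}

Proposition~\ref{p-zero} rests on two lemmas.

\begin{lemma}\label{l-compact}
If $K$ is compact and $\delta(K)\le k$, then $c(K)=0$.
\end{lemma}

\begin{lemma}\label{l-union}
If $E_1\subset E_2\subset\cdots$ are arbitrary sets with union $E$, then $c(E)=\sup_jc(E_j)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p-zero}]
The set function $c$ is finite and monotone. By (b), $c(E)$ is the infimum of $c(G)$ over the open sets $G\supset E$. By Lemma~\ref{l-union}, $c$ is continuous along increasing sequences. Choquet's capacitability theorem \cite[Theorem~30.13]{Ke} states that a set function with these properties satisfies $c(E)=\sup\{c(K):K\subset E\text{ compact}\}$ for every analytic $E$. This supremum is $0$ by Lemma~\ref{l-compact}.
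\end{proof}

\begin{proof}[Proof of Lemma~\ref{l-compact}]
We may assume $K\neq\varnothing$. Fix $\eps>0$, and let $\mathscr C$ be the set of all pairs $(u,A)\in C_0(\R^n;\R^n)\times C_0(\R^n;\R^{n\times n})$ with
\[
\sup|u|<\eps,\qquad \sup\dist(A,\PP)<\eps,\qquad \max_K\dist(A,\PP_k)<\eps .
\]
This set is open, convex and nonempty. If $(g,dg)\in\mathscr C$ for some $g\in C^\infty_c(\R^n;\R^n)$, then $g$ is $\eps$-admissible for $K$ and we are done.

Otherwise the Hahn--Banach theorem gives a vector-valued measure $\nu$ and a matrix-valued measure $T$, not both zero, such that the functional
\[
\Phi(u,A):=\int u\cdot d\nu+\int A\cdot dT
\]
vanishes on all pairs $(g,dg)$ and is nonnegative on $\mathscr C$. The first property says that the divergence of the $i$-th row of $T$ is $\nu_i$, so the rows are normal $1$-currents. Write $T=\tau\mu$ with $\mu:=|T|$, and let $P(x)$ be the orthogonal projection onto $V(\mu,x)^\perp$. By (B) the rows of $\tau(x)$ lie in $V(\mu,x)$, hence $P\cdot\tau=0$ $\mu$-a.e. Moreover $P(x)\in\PP_k$ for $\mu$-a.e.~$x\in K$, because $\delta(K)\le k$.

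Take continuous maps converging to $P$ in $L^1(\mu)$, compose them with the nearest-point projection onto $\PP_k$, and multiply the $l$-th of them by $(1-l\,\dist(x,K))^+$. We obtain continuous, compactly supported maps $A_l:\R^n\to\PP$ with $A_l(K)\subset\PP_k$ and $A_l\to1_KP$ in $L^1(\mu)$. Thus $\Phi(0,A_l)\to0$.

If $\sup|u|<\eps$ and $\sup|B|<\eps$, then $(u,A_l+B)\in\mathscr C$, and letting $l\to\infty$ we get $\Phi(u,B)\ge0$. A linear functional which is nonnegative near $0$ vanishes. This contradicts $(\nu,T)\ne0$.
\end{proof}

For Lemma~\ref{l-union} we need an elementary way of gluing maps, proved in Section~\ref{s-app}.

\begin{lemma}\label{l-glue}
Let $\chi_i:\R^n\to[0,1]$ be smooth and compactly supported, with $\sum_i\chi_i\le1$. Let $g,h_i:\R^n\to\R^n$ have uniformly bounded Lipschitz constants, and assume that $|h_i-g|\le\eta_i$ on $\spt\chi_i$, where $\sum_i\eta_i(1+\Lip(\chi_i))\le\eps$. Then $\tilde g:=g+\sum_i\chi_i(h_i-g)$ is Lipschitz, $|\tilde g-g|\le\eps$, the series can be differentiated term by term a.e., and
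\[
\Big|d\tilde g-\Big(1-\sum_i\chi_i\Big)dg-\sum_i\chi_i\,dh_i\Big|\le\eps\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l-union}]
We glue together maps that are admissible for the single sets $E_j$. The difficulty is that near a point of $E$ we may be using a map that satisfies (b) only elsewhere. We therefore prepare many nested neighbourhoods of each $E_j$ and select one at random, so that at any given point this happens with small probability.

Fix $\eps>0$ and set $s:=\sup_jc(E_j)+\eps$. It suffices to find a map which is $(s+(1+\sqrt n)\eps)$-admissible for $E$.

\step{Step 1. The functions $\psi_i$.}
Let $B_1,B_2,\dots$ be the balls with rational centre and radius. Let $\psi_i:\R^n\to[0,1]$ be smooth, equal to $1$ on $B_i$, and supported in the concentric ball of twice the radius. Set
\[
\eta_i:=\eps\,2^{-i}\Big(1+\sum_{l\le i}\Lip(\psi_l)\Big)^{-1}.
\]
For every open set $G$ we fix a set of indices $I(G)$ such that the balls $B_i$ with $i\in I(G)$ cover $G$, while the supports of the corresponding $\psi_i$ are contained in $G$ and form a locally finite family in $G$.

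\step{Step 2. The maps $g$ and $h_{ij}$.}
Let $g_j$ be $s$-admissible for $E_j$. By the Arzel\`a--Ascoli theorem a subsequence converges locally uniformly to a Lipschitz map $g$, and $g$ satisfies (a) because $\dist(\cdot,\PP)$ is convex. Since $g_l$ is $s$-admissible for $E_j$ whenever $l\ge j$, for all $i,j$ we can choose a map $h_{ij}$ satisfying (a), and an open set $O_{ij}\supset E_j$, such that
\[
|h_{ij}-g|\le\eta_i\ \text{ on }\spt\psi_i,\qquad \dist(dh_{ij},\PP_k)\le s\ \text{ a.e.\ in }O_{ij}.
\]

\step{Step 3. Nested neighbourhoods.}
For every $j$ we set $G_j^0:=\R^n$ and
\[
G_j^{q+1}:=G_j^q\setminus\bigcup_{i\in I(G_j^q)}(\spt\psi_i\setminus O_{ij}).
\]
These sets are open by local finiteness, they decrease in $q$, and they contain $E_j$. By construction,
\begin{equation}\label{e-nest}
G_j^{q+1}\cap\spt\psi_i\subset O_{ij}\quad\text{for all }i\in I(G_j^q).
\end{equation}
Choose positive integers $N_j$ with $\sum_j1/N_j\le\eps$. Then $G:=\bigcup_jG_j^{N_j}$ is an open set containing $E$.

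\step{Step 4. The maps $\tilde g_{\mathbf q}$.}
Let $\mathbf q=(q_j)$ be a sequence with $q_j\in\{0,\dots,N_j-1\}$. Set $I:=\bigcup_jI(G_j^{q_j})$. For $i\in I$, let $j(i)$ be the least $j$ with $i\in I(G_j^{q_j})$, and set
\[
\chi_i:=\psi_i\prod_{l\in I,\ l<i}(1-\psi_l).
\]
Then $\Lip(\chi_i)\le\sum_{l\le i}\Lip(\psi_l)$. The sum $\sum_{i\in I}\chi_i=1-\prod_{i\in I}(1-\psi_i)$ is at most $1$, and it equals $1$ on $G$. We can thus apply Lemma~\ref{l-glue} to
\[
\tilde g_{\mathbf q}:=g+\sum_{i\in I}\chi_i\,(h_{i\,j(i)}-g),
\]
and by convexity $\tilde g_{\mathbf q}$ satisfies (a) with $s+\eps$ in place of $s$.

Call $\mathbf q$ \emph{bad} for $x$ if $x\in G_j^{q_j}\setminus G_j^{q_j+1}$ for some $j$. Suppose that $\mathbf q$ is not bad for $x$ and that $\chi_i(x)>0$, and write $j=j(i)$. Then $x\in\spt\psi_i\subset G_j^{q_j}$, hence $x\in G_j^{q_j+1}$, hence $x\in O_{ij}$ by \eqref{e-nest}. Therefore, for a.e.~$x\in G$,
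\begin{equation}\label{e-bad}
\dist(d\tilde g_{\mathbf q}(x),\PP_k)\le
\begin{cases}
s+\eps&\text{if $\mathbf q$ is not bad for $x$,}\\
s+\eps+\sqrt n&\text{in any case.}
\end{cases}
\end{equation}

\step{Step 5. Averaging.}
Let the $q_j$ be independent and uniformly distributed, and let $\bar g$ be the expectation of $\tilde g_{\mathbf q}$. Each term of the series defining $\tilde g_{\mathbf q}$ is a Borel function of $\mathbf q$ with countably many values, and the derivatives $d\tilde g_{\mathbf q}$ are uniformly bounded. By Fubini's theorem, $d\bar g$ is a.e.\ the expectation of $d\tilde g_{\mathbf q}$. In particular $\bar g$ satisfies (a) with $s+\eps$.

For given $x$ and $j$, at most one value of $q_j$ has $x\in G_j^{q_j}\setminus G_j^{q_j+1}$. So $\mathbf q$ is bad for $x$ with probability at most $\sum_j1/N_j\le\eps$. Now \eqref{e-bad} and Jensen's inequality give $\dist(d\bar g,\PP_k)\le s+\eps+\sqrt n\,\eps$ a.e.\ in $G$.
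\end{proof}

\section{Proof of Theorem~\ref{t-scalar}}\label{s-scalar}

The proof has two parts. Lemma~\ref{l-realize} turns any bounded recursion driven by matrices in $\PP$ into a Lipschitz map whose difference quotients follow that recursion at the points of $E$. Lemma~\ref{l-rule} provides a recursion with the right properties, and involves only linear algebra.

\begin{parag}[Bounded rules]
Let $Y$ be a separable Hilbert space. A \emph{rule} assigns to each $j\ge0$ and each $(A_0,\dots,A_{j-1})\in\PP^j$ a linear map $M_j:\R^n\to Y_j$, depending continuously on $(A_0,\dots,A_{j-1})$. Here $Y_j$ is a fixed finite-dimensional subspace of $Y$. Given a sequence $(A_j)$ in $\PP$, we set
\[
S_0:=0,\qquad S_{j+1}:=S_j+M_jA_j .
\]
The rule is \emph{bounded} if there is $C$ such that $\|S_j\|\le C$ for all $j$ and all sequences. In this case $\|M_j\|\le2C$, as one sees by taking $A_j=I$.
\end{parag}

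\begin{lemma}\label{l-realize}
Let a bounded rule be given, and let $E$ be analytic with $\delta(E)\le k$. Then there are a $G_\delta$ set $\tilde E\supset E$, continuous maps $A_j:\tilde E\to\PP_k$, and a Lipschitz map $F:\R^n\to Y$ with the following property. For every $x\in\tilde E$ there are positive numbers $r_j(x)\to0$ such that, for every unit vector $v$, the sequence
\[
\frac{F(x+r_j(x)v)-F(x)}{r_j(x)}-S_j(x)v
\]
converges. Here $S_j(x)$ are the sums associated with the sequence $(A_j(x))$.
\end{lemma}

\begin{lemma}\label{l-rule}
There is a bounded rule with values in $Y=\ell^2\oplus\R^{2n}\oplus\R$, with sums $S_j=(H_j,L_j,p_j)$, which has the following property. For any sequence $(A_j)$ in $\PP_k$, the subspace $V:=\{v:S_jv\text{ converges}\}$ has dimension at most $k$. If $\dim V=k$, there is $a>0$ such that
\[
\limsup_{j\to\infty}|p_{j+1}v-p_jv|\ge a\,\dist(v,V)\quad\text{for all }v\in\R^n.
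\]
\end{lemma}

We also need a measurability statement, proved in Section~\ref{s-app}.

\begin{lemma}\label{l-borel}
In the setting of Lemma~\ref{l-realize}, $x\mapsto\{v:S_j(x)v\text{ converges}\}$ is a Borel map from $\tilde E$ to $\Gr(\R^n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t-scalar}]
Apply Lemma~\ref{l-realize} to the rule of Lemma~\ref{l-rule}. Set $\sigma(x):=\{v:S_j(x)v\text{ converges}\}$ for $x\in\tilde E$, and $\sigma(x):=\R^n$ otherwise. This map is Borel. If $v$ is a unit vector and $D_vF(x)$ exists, then $v\in\sigma(x)$. Hence $\sigma$ is a tangent field by Lemma~\ref{l-field}(ii), and statement (i) holds by Lemma~\ref{l-rule}.

Let $f$ be the last component of $F$. For $x\in E$ and $|v|=1$, the difference quotients of $f$ at the scales $r_j(x)$ differ from $p_j(x)v$ by a convergent sequence. Therefore
\[
D_v^+f(x)-D_v^-f(x)\ge\limsup_{j\to\infty}|p_{j+1}(x)v-p_j(x)v|,
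\]
and (ii) follows from Lemma~\ref{l-rule} and homogeneity in $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l-realize}]
We construct decreasing open sets $U_j\supset E$ and Lipschitz maps $F_j:\R^n\to Y_0+\dots+Y_{j-1}$ of class $C^1$ in $U_j$, together with maps $A_0,\dots,A_{j-1}$ which are continuous from $U_j$ to $\PP_k$. We start from $U_0:=\R^n$ and $F_0:=0$. Assume that stage $j$ has been reached.

\step{Step 1. The scale $r_j$.}
Let $\rho_j(x)$ be the supremum of all $r\in[0,2^{-j}]$ such that $B(x,r)\subset U_j$ and $\|dF_j(y)-dF_j(y')\|\le2^{-j}$ for all $y,y'\in B(x,r)$. This function is $1$-Lipschitz, positive in $U_j$, and zero elsewhere. Set $r_j:=\frac12\min\{\rho_0,\dots,\rho_j\}$. Then $r_j$ is $\frac12$-Lipschitz, is positive exactly in $U_j$, and decreases in $j$.

\step{Step 2. The next map.}
Write $M_j(x):=M_j(A_0(x),\dots,A_{j-1}(x))$, which is continuous in $U_j$. Choose a smooth map $\tilde M_j$ on $U_j$, with values in the linear maps $\R^n\to Y_j$, such that $\|\tilde M_j-M_j\|\le2^{-j}$. Apply Proposition~\ref{p-local} with
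\[
U:=U_j,\qquad\eps:=2^{-j},\qquad\omega:=\frac{2^{-j}r_j}{1+\|\tilde M_j\|+\|d\tilde M_j\|},
\]
and call $g_j$ and $U_{j+1}$ the resulting map and open set. For $x\in U_{j+1}$, let $A_j(x)$ be the point of $\PP_k$ nearest to $dg_j(x)$. For a.e.~$x\in U_j\setminus U_{j+1}$, let it be the point of $\PP$ nearest to $dg_j(x)$.

Set $u_j:=\tilde M_jg_j$ in $U_j$ and $u_j:=0$ elsewhere, and let $F_{j+1}:=F_j+u_j$. Then
\begin{equation}\label{e-small}
|u_j|\le2^{-j}r_j\quad\text{in }\R^n.
\end{equation}
Moreover, a.e.\ in $U_j$ and everywhere in $U_{j+1}$,
\begin{equation}\label{e-incr}
du_j=M_jA_j+R_j\quad\text{with}\quad\|R_j\|\le(2C+3)2^{-j},
\end{equation}
because $R_j=\tilde M_j(dg_j-A_j)+(\tilde M_j-M_j)A_j+(d\tilde M_j)g_j$. Thus $u_j$ is locally Lipschitz in $U_j$ with bounded derivative, and by \eqref{e-small} it is bounded by the distance from the complement of $U_j$. It follows that $u_j$ is Lipschitz in $\R^n$, and $du_j=0$ a.e.\ outside $U_j$. This completes the inductive step.

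\step{Step 3. The limit map.}
Given $j$ and $x$, let $l$ be the number of indices $i<j$ with $x\in U_i$. By \eqref{e-incr}, for a.e.~$x$ we have $dF_j(x)=S_l(x)+\sum_{i<l}R_i(x)$. Hence $\Lip(F_j)\le5C+6$. By \eqref{e-small} the maps $F_j$ converge to a Lipschitz map $F$, and $|F-F_j|\le2^{1-j}r_j$.

Let $\tilde E:=\bigcap_jU_j$, and take $x\in\tilde E$ and $|v|=1$. Write $r:=r_j(x)$ and $y:=x+rv$. Then $r_j(y)\le\frac32r$, and the definition of $\rho_j$ gives
\[
|F(y)-F(x)-r\,dF_j(x)v|\le2^{-j}r+2^{1-j}\big(r+\tfrac32r\big)=6\cdot2^{-j}r .
\]
To conclude, note that $dF_j(x)-S_j(x)=\sum_{i<j}R_i(x)$ converges as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l-rule}]
The three components have different roles. The first forces $A_j$ to converge to the projection onto $V^\perp$. The second stays in the unit ball and oscillates on $V^\perp$, in those directions of $\R^{2n}$ where the ball leaves room. The third reads the second through a linear functional, which slides along a spiral of finite length until it finds such a direction.

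\step{Step 1. Definition of the rule.}
We fix the following objects:
\begin{itemize}
\item linear isometries $J_j:\R^n\to\ell^2$ with mutually orthogonal ranges;
\item vectors $w_j\in\R^n$, equal to $0$ for even $j$ and running cyclically through the standard basis $e_1,\dots,e_n$ for odd $j$;
\item an orthonormal basis $b_0,\dots,b_{2n-1}$ of $\R^{2n}$, and the continuous $4n$-periodic path $\zeta$ which equals $b_i$ on $[2i,2i+1]$ and is affine between these intervals.
\end{itemize}
Thus $|\zeta|\le1$ and $\Lip(\zeta)\le2$, and the spiral $\xi(t):=e^{-t}\zeta(t)$, $t\ge0$, has length at most $3$.

We start from $H_0=0$, $L_0=0$, $p_0=0$, $t_0=0$. Writing $Q_j:=I-L_jL_j^*$ and $z_j:=\zeta(t_j)$, we set
\begin{align*}
H_{j+1}&:=H_j(I-A_j)+J_jA_j,\\
L_{j+1}&:=L_j(I-A_j)+Q_j(z_j\otimes w_j)A_j,\\
p_{j+1}v&:=p_jv+\xi(t_j)\cdot(L_{j+1}v-L_jv),\\
t_{j+1}&:=\begin{cases}t_j&\text{for even $j$,}\\ t_j+\big(\tfrac14-z_j\cdot Q_jz_j\big)^+&\text{for odd $j$.}\end{cases}
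\end{align*}
The increment of $(H_j,L_j,p_j)$ has the form $M_jA_j$, where $M_j$ depends continuously on $A_0,\dots,A_{j-1}$. So this is a rule.

\step{Step 2. The rule is bounded.}
The ranges of $H_j$ and $J_j$ are orthogonal. If $\|H_j\|\le1$, then
\[
|H_{j+1}v|^2\le|(I-A_j)v|^2+|A_jv|^2\le|v|^2,
\]
so $\|H_j\|\le1$ for all $j$.

Assume that $\|L_j\|\le1$, so that $0\le Q_j\le I$. Since $L_{j+1}$ is affine in $A_j$, it suffices to prove $\|L_{j+1}\|\le1$ when $A_j$ is an orthogonal projection $\Pi$. In that case, with $Z:=z_j\otimes w_j$,
\[
L_{j+1}L_{j+1}^*=L_j(I-\Pi)L_j^*+Q_jZ\Pi Z^*Q_j\le L_jL_j^*+Q_j^2\le I .
\]
Hence $\|L_j\|\le1$ for all $j$, and consequently $0\le t_{j+1}-t_j\le\frac14$.

Finally, summation by parts gives
\[
p_jv=\xi(t_j)\cdot L_jv-\sum_{i<j}\big(\xi(t_{i+1})-\xi(t_i)\big)\cdot L_{i+1}v .
\]
Since $(t_j)$ is nondecreasing and the spiral has length at most $3$, we get $\|p_j\|\le4$.

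\medskip
From now on $(A_j)$ is a sequence in $\PP_k$, and $P$ is the orthogonal projection onto $V^\perp$.

\step{Step 3. We have $\dim V\le k$, and if equality holds then $A_j\to P$.}
By orthogonality $|H_{j+1}v-H_jv|\ge|A_jv|$, so $A_jv\to0$ for $v\in V$. Any cluster point $A$ of $(A_j)$ therefore belongs to $\PP_k$ and vanishes on $V$. Hence $A=PAP\le P$ and
\[
n-k\le\tr A\le\tr P=n-\dim V.
\]
If $\dim V=k$, then $P-A\ge0$ has trace $0$, and so $A=P$.

\medskip
In the last two steps we assume that $\dim V=k$.

\step{Step 4. The sequence $(t_j)$ is bounded.}
By the definition of $V$, the maps $L_j(I-P)$ converge to some $\Lambda$, and $\Lambda P=0$. For even $j$ we have $L_{j+1}=L_j(I-A_j)$. Thus, by Step~3,
\begin{equation}\label{e-odd}
L_j\to\Lambda\quad\text{and}\quad Q_j\to Q:=I-\Lambda\Lambda^*\quad\text{along odd }j.
\end{equation}
Since $\Lambda$ is a contraction defined on $\R^n$, we have $\tr Q\ge n$. So $b_i\cdot Qb_i\ge\frac12$ for some $i$, and for all large $j$ the equality $\zeta(t_j)=b_i$ implies $t_{j+1}=t_j$.

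Every period of $\zeta$ contains an interval of length $1$ on which $\zeta=b_i$, and the increments of $t_j$ are at most $\frac14$. If $t_j$ tended to infinity, it would enter one of these intervals at an arbitrarily late time and then remain constant, which is absurd.

\step{Step 5. Conclusion.}
Let $t:=\lim t_j$ and $z:=\zeta(t)$. Since $t_{j+1}-t_j\to0$, we get from \eqref{e-odd} that $z\cdot Qz\ge\frac14$. Along the odd indices $j$ with $w_j=e_l$,
\begin{align*}
p_{j+1}v-p_jv&=e^{-t_j}\big[(z_j\cdot Q_jz_j)(e_l\cdot A_jv)-z_j\cdot L_jA_jv\big]\\
&\to e^{-t}(z\cdot Qz)(e_l\cdot Pv),
\end{align*}
because $L_jA_j\to\Lambda P=0$. Choosing $l$ with $|e_l\cdot Pv|\ge|Pv|/\sqrt n$, we obtain the claim with $a:=e^{-t}/(4\sqrt n)$.
\end{proof}

\section{Proof of Theorem~\ref{t-main} and of its corollaries}\label{s-main}

The optimality of $k+1$ is proved at the end of this section.

\begin{proof}[Proof of Theorem~\ref{t-main}]
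Clearly (ii) implies (iii), and (iii) implies (i) by (A).

Assume (i). The set $E$ is analytic, and $V(\mu,x)\ne\R^n$ for $\mu$-a.e.~$x\in E$ and every $\mu$, so $\delta(E)\le n-1$. It thus suffices to construct $f$ with values in $\R^{k+1}$ when $\delta(E)\le k\le n-1$.

We define analytic sets $E=E_k\supset E_{k-1}\supset\dots\supset E_{-1}$ with $\delta(E_i)\le i$. Given $E_i$ with $i\ge0$, let $\sigma_i$ and $f_i$ be provided by Theorem~\ref{t-scalar}, applied with $i$ in place of $k$. Set
\[
E_{i-1}:=\big\{x\in E_i:\ \dim\sigma_i(x)<i,\ \text{ or }\ W\subset\sigma_i(x)\text{ for some }W\in\A_x\big\}.
\]
This set is analytic, because $\sigma_i$ is Borel and projections of analytic sets are analytic.

Let $\mu$ be any measure. For $\mu$-a.e.~$x\in E_{i-1}$, the space $V(\mu,x)$ is contained in $\sigma_i(x)$ by Lemma~\ref{l-field}(i), and it contains no $W\in\A_x$ by assumption. In both cases of the definition of $E_{i-1}$ it follows that $\dim V(\mu,x)<i$. Hence $\delta(E_{i-1})\le i-1$. Testing with Dirac masses shows that $E_{-1}$ is empty.

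Set $f:=(f_0,\dots,f_k)$, and let $(x,W)\in\A$. Then $x\in E_i\setminus E_{i-1}$ for some $i\ge0$. So $\dim\sigma_i(x)=i$, and there is $v\in W\setminus\sigma_i(x)$. By Theorem~\ref{t-scalar}(ii) the derivative $D_vf_i(x)$ does not exist, not even as a one-sided limit. Thus $f$ is not differentiable at $x$ with respect to $W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-field}]
By Lemma~\ref{l-field}, (iii) implies (ii) and (ii) implies (i). Assume (i), and let $\A$ be the Borel set of all $(x,W)$ such that $W$ is a line not contained in $\sigma(x)$. Theorem~\ref{t-main} gives (iii). It also gives the bound on the codomain, since here $E=\{x:\sigma(x)\ne\R^n\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-curves}]
The condition is necessary by Lemma~\ref{l-field}(ii). For sufficiency we check statement (i) of Theorem~\ref{t-main} for the analytic set $\A:=\{(x,\R v):(x,v)\in A\}$.

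Suppose that it fails for some $\mu$. By the Jankov--von Neumann selection theorem \cite[Theorem~18.1]{Ke}, there are a Borel set $B$ with $\mu(B)>0$ and a Borel vectorfield $v$, vanishing outside $B$, such that $(x,v(x))\in A$ and $v(x)\in V(\mu,x)$ for all $x\in B$. By (C), $v$ is the density with respect to $\mu$ of a normal $1$-current $T=\tau|T|$. In particular $\tau=v$ on a Borel set $B'\subset B$ with $|T|(B')>0$.

By (D) there is a $1$-rectifiable set which is tangent to $v$ on a subset of $B'$ of positive length. Hence there is a curve $\gamma$ such that $\gamma(t)\in B'$ and $\dot\gamma(t)=\pm v(\gamma(t))$ for all $t$ in a set of positive measure. Either $\gamma$ or the reversed curve contradicts the assumption on $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-dim}]
Statements (i) and (ii) are equivalent by Theorem~\ref{t-scalar}(i) and Lemma~\ref{l-field}(i). Statements (i) and (iii) are equivalent by Theorem~\ref{t-main}, applied to $\A:=E\times\{W:\dim W=k+1\}$.

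A Lebesgue null set is contained in a Borel null set $E$, and it remains to show that $\delta(E)\le n-1$. Given $\mu$, let $\mu'$ be its restriction to $\{x\in E:V(\mu,x)=\R^n\}$. By (A), every Lipschitz function is differentiable $\mu'$-a.e. By \cite[Theorem~1.14]{DR}, a measure with this property is absolutely continuous with respect to Lebesgue measure. Hence $\mu'=0$.
\end{proof}

\begin{parag}[Optimality of the codomain]
The case $k=0$ is trivial, so let $1\le k\le n-1$ and identify $\R^{k+1}$ with a subspace $W_0$ of $\R^n$. By \cite{PS} there is a Borel set $E\subset W_0$, Lebesgue null in $W_0$, which contains a differentiability point of every Lipschitz map $W_0\to\R^k$. So no map with values in $\R^k$ satisfies the conclusion of Theorem~\ref{t-main} for $\A:=E\times\{W_0\}$.

On the other hand, Corollary~\ref{c-dim} gives a Lipschitz map $W_0\to\R^{k+1}$ which is differentiable at no point of $E$. Composing it with the projection onto $W_0$, we see that $\A$ satisfies statement (iii) of Theorem~\ref{t-main}, and hence (i). Finally, the map equal to $W_0$ on $W_0$ and to $\R^n$ elsewhere is a tangent field. Thus $V(\mu,x)$ is a proper subspace of $W_0$ for $\mu$-a.e.~$x\in E$ and every $\mu$, and $\delta(E)\le k$.
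\end{parag}

\section{Appendix: three auxiliary proofs}\label{s-app}

\begin{proof}[Proof of Lemma~\ref{l-glue}]
The series converges uniformly, and its sum is bounded by $\eps$. The derivative of its $i$-th term is, a.e.,
\[
\chi_i\,(dh_i-dg)+(h_i-g)\otimes\nabla\chi_i .
\]
The norms of the first summands add up to a bounded function, and those of the second add up to at most $\eps$. By dominated convergence the series of the derivatives converges in $L^1_{\mathrm{loc}}$. Its sum is therefore the distributional derivative of $\tilde g-g$, and all claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-local}]
Let $\{\chi_i\}$ be a smooth, locally finite partition of unity on $U$, with compact supports in $U$. Choose $\eta_i>0$ such that $\eta_i\le\omega/2$ on $\spt\chi_i$ and $\sum_i\eta_i(1+\Lip(\chi_i))\le\min\{\eps/4,1\}$. By Proposition~\ref{p-zero} there are maps $h_i$ which are $\eta_i$-admissible for $E$; let $O_i\supset E$ be the corresponding open sets. Set
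\[
h:=\sum_i\chi_ih_i,\qquad U':=U\setminus\bigcup_i(\spt\chi_i\setminus O_i).
\]
The set $U'$ is open and contains $E$, and $|h|\le\omega/2$ in $U$. Lemma~\ref{l-glue}, applied with $g=0$, shows that $h$ is Lipschitz, that $\dist(dh,\PP)\le\eps/2$ a.e., and that $\dist(dh,\PP_k)\le\eps/2$ a.e.\ in $U'$.

Now let $\{\chi_i'\}$ be a partition of unity of the same kind on $U'$. Choose $\eta_i'>0$ such that $\eta_i'\le\omega/2$ on $\spt\chi_i'$ and $\sum_i\eta_i'(1+\Lip(\chi_i'))\le\eps/2$. Let $h_i'$ be a mollification of $h$ at a scale smaller than the distance of $\spt\chi_i'$ from the complement of $U'$, and so small that $|h_i'-h|\le\eta_i'$. By convexity, $\dist(dh_i',\PP_k)\le\eps/2$ on $\spt\chi_i'$.

The map $g:=h+\sum_i\chi_i'(h_i'-h)$ equals $\sum_i\chi_i'h_i'$ in $U'$, and so it is smooth there. By Lemma~\ref{l-glue} it satisfies (i), and it satisfies the inequality in (ii) a.e.\ in $U'$, hence everywhere in $U'$.
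\end{proof}

\begin{proof}[Proof of Lemma~\ref{l-borel}]
The function $q(x,v):=\limsup_{i,j\to\infty}|S_i(x)v-S_j(x)v|$ is Borel in $x$ and is a seminorm in $v$. Its kernel $\sigma(x)$ is the subspace in the statement. For every $w\in\R^n$,
\[
\dist(w,\sigma(x))=\lim_{l\to\infty}\ \inf_{v\in\mathbb Q^n}\big(|w-v|+l\,q(x,v)\big),
\]
which is a Borel function of $x$. By polarization, the orthogonal projection onto $\sigma(x)^\perp$ is a Borel function of $x$, and so is $\sigma(x)$.
\end{proof}

\end{document}
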